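\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{emf}[thm]{}
\newtheorem{rem}[thm]{Remark}

\def\Int{\operatorname{Int}}
\def\lk{\operatorname{lk}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\p{\partial}

\begin{document}
\title[Any two contact structures differ by one flip]
{Any two contact structures on a $3$-manifold differ by one flip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Lutz twist changes a contact structure inside a solid torus, but its result is always overtwisted. We study a smaller modification, called a flip. It exchanges the two tight contact structures on a solid torus whose meridian meets the dividing set in four points.

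We prove that every contact structure on a closed connected oriented $3$-manifold, tight or not, is obtained from every other one by a single flip. For finitely many structures the flips can be made along disjoint solid tori. In particular, any two homotopic contact structures are the Legendrian surgeries on the two stabilizations of one Legendrian knot.

The theorem holds relative to a link. Hence any two transverse knots of the same knot type differ by one flip, and they have contact surgery diagrams that differ in one zigzag. For zero-homologous knots, the Bennequin invariants differ by twice the linking number of the knot with the solid torus.
\end{abstract}

\maketitle

\section{Introduction}
All manifolds and maps are smooth, and $M$ is a closed connected oriented $3$-manifold. Contact structures are positive and cooriented. Two of them are {\em homotopic\/} if they are homotopic as plane fields, and {\em isotopic\/} if an isotopy of $M$ carries one to the other. A contact structure is {\em overtwisted\/} if some embedded disk is tangent to it along its whole boundary, and {\em tight\/} otherwise.

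A {\em transverse link\/} is an oriented link that crosses the contact planes positively. A {\em Legendrian link\/} is tangent to them. An oriented Legendrian knot $L$ has two {\em stabilizations\/} $S_+L$ and $S_-L$, obtained by adding one of the two possible zigzags to its front. {\em Legendrian surgery\/} is contact surgery with coefficient $-1$ with respect to the contact framing.

Chernov~\cite{Chernov} showed that transverse knots have a relative framing in many contact manifolds, including all tight ones, and that Vassiliev invariants then see only the resulting framed knot. This extends the theorem of Fuchs and Tabachnikov~\cite{FT} for $\R^3$. He identified the basic problem of the theory as that of understanding transverse knots that are different but give the same framed knot. Such knots were found by Birman and Menasco~\cite{BM}, using flypes of closed braids, and by Etnyre and Honda~\cite{EH}, using solid tori that cannot be thickened.

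In how many ways can two transverse knots of one knot type differ? After a smooth isotopy they become one knot that is transverse to two contact structures. So this is a case of a more basic question: how can two contact structures on the same manifold differ?

If the second structure is overtwisted, the answer is classical. By the theorems of Lutz~\cite{Lutz} and Eliashberg~\cite{EliashbergOT}, it is obtained from the first by Lutz twists, which take place in solid tori. A Lutz twist never produces a tight structure. Tight structures can be related by contact surgeries, by the theorem of Ding and Geiges~\cite{DG}; see Kegel, Nonino and Yadav~\cite{KNY} for bounds on the number of surgeries, and Kegel, Stenhede and V\'ertesi~\cite{KSV} for the moves between diagrams. These results do not give a solid torus in $M$ outside which the two structures agree.

We show that such a solid torus always exists, and that the change inside it can be taken to be the smallest possible. A solid torus with convex boundary whose meridian meets the dividing set in four points carries exactly two tight structures. We call the replacement of one by the other a {\em flip}. Our main result, Theorem~\ref{main}, says that {\em any two contact structures on $M$ differ, up to isotopy, by a single flip}. There is no assumption on their homotopy classes, tightness, fillability or Giroux torsion. Moreover, for any $\xi_0,\dots,\xi_n$ the flips that turn $\xi_0$ into $\xi_1,\dots,\xi_n$ can be made along disjoint solid tori.

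It follows that two homotopic contact structures are the Legendrian surgeries on $S_+L$ and $S_-L$ for one Legendrian knot $L$ in some contact manifold, see Theorem~\ref{surgery}. It also follows that two transverse knots of the same knot type differ by one flip, see Theorem~\ref{knots}. Thus one move, applied once and without stabilizing the knots, accounts for every example of transverse non-simplicity. This should be compared with the SZ move of Lipshitz, Ng and Sarkar~\cite{LNS}, a local exchange of two zigzag tangles that accounts for the flype examples.

The proof uses the convex surface theory of Giroux~\cite{Giroux} and Honda~\cite{Honda, HondaGluing}. It starts, as in the work of Colin, Giroux and Honda~\cite{CGH}, by making the structures agree near the $1$-skeleton of a triangulation. We then encode the remaining difference in each $3$-simplex by a plane graph with two spanning trees. (Spanning trees were used to describe tight structures by K\'alm\'an and Mathews~\cite{KM}.) The main new step is Lemma~\ref{split}, which turns a move on this graph into a disk on which the two structures agree. It is used both to shrink the difference to a union of solid tori and to merge these into one. The merging was suggested by the relations between zigzags of parallel strands in the work of Etnyre and V\'ertesi~\cite{EV}. For more than two structures we also use one of the solid tori of Etnyre and Honda.

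\section{Flips}

\subsection{Some facts about convex surfaces}\label{facts}
We write $\Gamma$ for the dividing set of a convex surface and $R_\pm$ for its positive and negative regions. The boundary of a convex surface is always Legendrian and has the standard collar. After cutting along a convex surface we round the edges. The rule by which dividing curves are joined across an edge depends only on the contact structure near that edge. The following facts are found in~\cite{EliashbergTight, Giroux, Honda, HondaGluing}.

\begin{description}
\item[F1] Disjoint closed curves on a convex surface, each transverse to $\Gamma$ and meeting $\Gamma$, can be made Legendrian by an isotopy through convex surfaces. This also holds relative to a Legendrian boundary.

\item[F2] Any singular foliation divided by $\Gamma$ becomes the characteristic foliation after an isotopy supported near the surface. The characteristic foliation determines the germ of the contact structure up to isotopy. Both statements hold relative to the boundary.

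\item[F3] In a tight manifold, the dividing set of a convex disk has no closed components, and that of a convex sphere is connected. Two tight structures on a ball that agree near its convex boundary are isotopic relative to the boundary. Two tight balls joined by a contact $1$-handle form a tight ball.

\item[F4] Let $S$ be the convex boundary of a tight ball. If attaching a bypass from the inside along an arc $\alpha\subset S$ would leave $\Gamma$ connected, then this bypass exists in the ball. This is the existence of trivial bypasses~\cite[Section~1.4]{HondaGluing}.
\end{description}

\begin{emf}\label{bypass}
{\em An orientation convention.\/}
In a small disk around the attaching arc of a bypass, $R_+$ consists of a strip and a half-disk. It meets the boundary of the small disk in three arcs. The bypass cuts the strip and joins one of its two ends to the half-disk. Which end is joined depends only on the side from which the bypass is attached.

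We orient the boundary of a ball so that, for a bypass attached from the inside, {\em the half-disk is joined to the end that follows it in the cyclic order of the three arcs}. This orientation is used only to define cyclic orders. The region $R_+$ is defined by the outward normal, as usual.
\end{emf}

\subsection{Definition of a flip and the main theorem}

\begin{defin}[of a flip torus]
A {\em flip torus\/} in $(M,\xi)$ is a solid torus $V$ with convex boundary such that $\xi|_V$ is tight and the dividing set of $\p V$ has one of the following two forms:
\begin{description}
\item[even] two parallel curves, each running twice along $V$;
\item[odd] four parallel curves, each running once along $V$.
\end{description}
In both cases a meridian meets the dividing set in four points.
\end{defin}

Four points on the boundary of a disk can be joined by two disjoint arcs in two ways. We call these the two {\em matchings}. Their Euler numbers $\chi(R_+)-\chi(R_-)$ are $+1$ and $-1$. The next lemma is a known case of the classification of tight solid tori.

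\begin{lem}[cf.~\cite{Honda}]\label{two}
Up to isotopy relative to the boundary, a flip torus carries exactly two tight structures with the given germ along the boundary. They are distinguished by the matching on a convex meridian disk whose boundary meets $\Gamma$ in four points. In the odd case both have $S^1$-invariant models.
\end{lem}

\begin{proof}
Cutting along the disk gives a ball. So by F2 and F3 the matching determines a tight structure. Conversely, either matching defines an $\R$-invariant structure on $D^2\times\R$, which is tight by Giroux's criterion. The two structures can be chosen to agree near $\p D^2\times \R$ and to be invariant under $(x,t)\mapsto(-x,t)$. Their quotients by $(x,t)\mapsto(\pm x,t+1)$ are the required tight solid tori. They have different relative Euler classes.
\end{proof}

\begin{defin}[of a flip]
The {\em flip\/} of $\xi$ along a flip torus $V$ is the contact structure $\xi^V$ that equals $\xi$ outside $V$ and is the other tight structure on $V$.
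\end{defin}

\begin{thm}\label{main}
Let $\xi_0,\xi_1,\dots,\xi_n$ be contact structures on $M$. Then $(M,\xi_0)$ contains pairwise disjoint flip tori $V_1,\dots,V_n$ such that $\xi_0^{V_j}$ is isotopic to $\xi_j$ for every $j$.

Suppose in addition that all the $\xi_j$ agree near a closed set $A$ whose complement is nonempty and connected. Then the $V_j$ can be chosen disjoint from $A$, and the isotopies can be chosen fixed near $A$.
\end{thm}

\begin{rem}
The modification cannot be made smaller: a ball, or a solid torus whose meridian meets $\Gamma$ twice, has only one tight structure. The number of solid tori cannot be reduced in general either. If all the $\xi_j$ agree outside $k$ solid tori, then the differences of their Euler classes span a subgroup of $H^2(M)$ of rank at most $k$.

An atoroidal $M$ has finitely many tight structures up to isotopy~\cite{CGH}. So by the theorem they are all tight fillings of one contact link complement.
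\end{rem}

We first treat two structures $\xi_0$ and $\xi_1$. We allow isotopies of both, since at the end an isotopy of $\xi_0$ can be undone by applying its inverse to everything.

\subsection{Difference regions and switches}

\begin{defin}
A {\em difference region\/} is a compact $3$-dimensional submanifold $W\subset M$ such that $\xi_0=\xi_1$ near $M\setminus\Int W$ and $\p W$ is convex.

A {\em switch\/} is a properly embedded disk in $W$ that is convex for both structures, whose boundary meets the dividing set of $\p W$ in four points, and on which $\xi_0$ and $\xi_1$ induce the two different matchings.

A {\em switch system\/} is a finite family of disjoint switches that cuts $W$ into balls on which both structures are tight. These balls are the {\em cells}. Each switch leaves two disks on the boundaries of the cells. We call these disks {\em ports}.
\end{defin}

\begin{lem}\label{open}
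Let $W$ be a difference region, and let $F\subset W$ be a properly embedded disk whose boundary is Legendrian and meets $\Gamma$. Suppose that, for $j=0,1$, the disk $F$ is isotopic relative to $\p F$ to a $\xi_j$-convex disk whose dividing set $\Gamma_j$ has no closed components.

Then, after isotopies of the structures in $\Int W$, there is a difference region $W'\subset W$ with a family of disjoint switches having the following property. For each $j$, cutting $(W',\xi_j)$ along these switches gives the same contact manifold as cutting $(W,\xi_j)$ along the convex disk.

The family can always be chosen nonempty. If $\Gamma_0$ and $\Gamma_1$ are isotopic, it can also be chosen empty.
\end{lem}

\begin{proof}
We may assume that $F$ is convex for both structures. Let $R^0$ and $R^1$ be its two positive regions. They meet $\p F$ in the same arcs, and every component of $R^j$ is a disk containing at least one of these arcs. Let $Q$ be the union of small half-disks along the arcs. Up to isotopy, $R^j$ is the union of $Q$ and of thin bands along a family $T_j$ of disjoint arcs. If we want a nonempty family of switches, we add one more disk to $Q$ and join it to a half-disk by one arc of $T_0$ and by one arc of $T_1$. This does not change the isotopy class of $R^j$.

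Put $T_0$ and $T_1$ in general position, with distinct endpoints, and add to $Q$ a small disk around every crossing. The arcs are now cut into disjoint segments. Choose a small disk $D$ around the midpoint of each segment. If the segment belongs to $T_j$, push two fingers of $R^{1-j}$ along it, from its two ends into $D$. Then $R^0=R^1$ outside the disks $D$, and in each $D$ the dividing sets are the two different matchings. If $\Gamma_0$ and $\Gamma_1$ are isotopic, we may instead make them equal and use no disks $D$.

Let $P$ be $F$ with the interiors of the disks $D$ removed. By F1 we make $\p P$ Legendrian for $\xi_0$. By F2 we give $\xi_1$ the same characteristic foliation as $\xi_0$ on a neighborhood of $P$ in $F$, and then arrange that $\xi_0=\xi_1$ near $P$. Let $W'$ be $W$ with a thin invariant neighborhood of $P$ removed and the edges rounded. The disks $D$ are the required switches.
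\end{proof}

\subsection{The graph of a cell}
Let $B$ be a cell, and let $R_+^j\subset\p B$ be the positive region for $\xi_j$. By F3 it is a disk. The two regions agree outside the ports. In each port, one of them is a band and the other is a pair of half-disks.

We define a graph $G(B)$ on the sphere $\p B$. Its {\em vertices\/} are the components of the positive region outside the ports. They are disks, since they are obtained by cutting a disk along arcs. Its {\em edges\/} are the ports. A port joins the vertices adjacent to its two positive boundary arcs. It has {\em color\/} $j$ if $R_+^j$ meets it in a band.

Thus $R_+^j$ is a thickening of the subgraph formed by all the vertices and the edges of color $j$. Since $R_+^j$ is a disk, {\em the edges of each color form a spanning tree of $G(B)$}. In particular, there are equally many ports of each color.

Let $e_0$ and $e_1$ be edges of colors $0$ and $1$ with a common endpoint $w$, and let $u_0$ and $u_1$ be their other endpoints. Define a new colored graph $G(B)/(e_0,e_1)$ as follows. Delete $w$, $e_0$ and $e_1$. Attach to $u_0$ the edges that come after $e_0$ and before $e_1$ in the cyclic order at $w$. Attach to $u_1$ the remaining edges at $w$.

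\begin{lem}\label{split}
Suppose that the edges of each color form a spanning tree of $G(B)/(e_0,e_1)$. Then, after isotopies supported near $B$, we can cut the difference region along a disk in $B$ near which $\xi_0=\xi_1$. The cell $B$ splits into two cells, one of which has exactly the two ports $e_0$ and $e_1$. No new switches are created.
\end{lem}

\begin{proof}
Join the two ports by an arc $a$ in the vertex $w$. It divides $w$ into two parts. Let $w'$ be the part that comes after $e_0$ and before $e_1$, and let $w''$ be the other part. Let $\Delta\subset\p B$ be a regular neighborhood of $e_0\cup a\cup e_1$.

The circle $\p\Delta$ lies in $\p W$ and meets the positive region in four arcs. In cyclic order they lie in $u_0,w',u_1,w''$, and we denote them by the same letters. (They are four different arcs even if the vertices $u_0$ and $u_1$ coincide.) By F1 we make $\p\Delta$ Legendrian, moving $\p W$ away from the switches, in the region where $\xi_0=\xi_1$.

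A dividing set on $\Delta$ without closed components is determined by the way its positive region connects these four arcs. The partitions are
\[
\xi_0:\ \{w'',u_0,w'\},\ \{u_1\},\qquad\qquad
\xi_1:\ \{w',u_1,w''\},\ \{u_0\}.
\]
For $\xi_0$, take the bypass arc that crosses the neck joining $w''$ to $u_0$ and $w'$, and then continues across $R_-$ to the component $\{u_1\}$. By~\ref{bypass}, the bypass from inside $B$ detaches $w''$ and joins it to $u_1$, because $w''$ follows $u_1$. For $\xi_1$, take the bypass arc that crosses the neck joining $w'$ to $u_1$ and $w''$, and then continues to the component $\{u_0\}$. The bypass from inside $B$ detaches $w'$ and joins it to $u_0$, because $w'$ follows $u_0$. In both cases the result is the same partition
\begin{equation}\label{target}
\{u_0,w'\},\ \{u_1,w''\}.
\end{equation}

After this change, the positive region of $\xi_j$ on the whole sphere is a thickening of the color $j$ subgraph of $G(B)/(e_0,e_1)$. By hypothesis it is a disk, so the dividing set is still connected. By F4 both bypasses exist.

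Push $\Delta$ across them. We find that in each of $(B,\xi_0)$ and $(B,\xi_1)$ the curve $\p\Delta$ bounds a convex disk with the dividing set~\eqref{target}. We turn the collars of the two disks to make them transverse to $\p B$. This is done in the same way for both, since $\xi_0=\xi_1$ near $\p\Delta$. The disks are isotopic in the ball $B$. Now apply Lemma~\ref{open} inside $B$, with the empty family. The two pieces of $B$ are tight for both structures because $B$ is.
\end{proof}

\begin{prop}\label{link}
Let $W$ be a difference region with a nonempty switch system. Then, after isotopies supported near $W$, the structure $\xi_1$ is obtained from $\xi_0$ by simultaneous flips along a nonempty family of disjoint flip tori lying near $W$.
\end{prop}

\begin{proof}
Suppose that a cell $B$ has more than two ports. Let $w$ be a leaf of the tree of color $0$, let $e_0$ be the edge of color $0$ at $w$, and let $e_1$ be the next edge in the cyclic order at $w$. All edges at $w$ other than $e_0$ have color $1$, and there is at least one of them. Passing to $G(B)/(e_0,e_1)$ deletes a leaf of the tree of color $0$ and contracts the edge $e_1$ of the tree of color $1$. So both remain spanning trees, and Lemma~\ref{split} splits off a cell with two ports.

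Repeating this, we arrange that every cell has two ports or none. A cell without ports is a component of $W$. By F3 we make the structures equal on it, and we discard it.

Every remaining component $V$ of $W$ is a cyclic chain of cells, hence a solid torus. The graph of each cell has two vertices joined by two edges. Therefore the dividing set crosses the annulus between the two ports in four parallel arcs. So the dividing set of $\p V$ consists of parallel curves that run four times along $V$ in total. The number of these curves is even, so it is two or four.

It remains to check that $\xi_j|_V$ is tight. By Lemma~\ref{two} there is a tight structure $\eta$ on $V$, with the same boundary germ, that induces the same matching as $\xi_j$ on one of the switches. Make the other switches $\eta$-convex. The dividing set on the boundary of a cell is connected only if exactly one of its two ports contains a positive band. Hence the matching on one port determines the matching on the other. Going around the chain, we see that $\eta$ and $\xi_j$ induce the same matching on every switch. By F2 and F3 they are isotopic. Thus $V$ is a flip torus, and $\xi_0$ and $\xi_1$ are its two tight structures.
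\end{proof}

\subsection{Sums of flip tori}

\begin{lem}\label{merge}
Let $V$ and $V'$ be disjoint flip tori in $(M,\xi)$, and let $\gamma$ be an arc joining them in their complement. Every neighborhood $N$ of $V\cup\gamma\cup V'$ contains a flip torus $V\#V'$ such that $\xi^{V\#V'}$ is isotopic to $(\xi^V)^{V'}$ by an isotopy supported in $N$. The core of $V\#V'$ is a band sum of the two cores along $\gamma$.
\end{lem}

\begin{proof}
Put $\xi_0=\xi$ and $\xi_1=(\xi^V)^{V'}$. Then $V\cup V'$ is a difference region, and one meridian disk in each solid torus gives a switch system. The first cell has vertices $v,w$ joined by edges $e_0,e_1$. The second has vertices $v',w'$ joined by edges $e_0',e_1'$. The subscripts are the colors.

Choose a point on the dividing arc of $\p w$ that leads from $e_0$ to $e_1$ in the cyclic order. Choose a point on the dividing arc of $\p w'$ that leads from $e_1'$ to $e_0'$. Slide the ends of $\gamma$ to these points, approximate $\gamma$ by a Legendrian arc, and add its standard neighborhood to the difference region as a contact $1$-handle.

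By F3 the two cells become one cell $B$. In $G(B)$ the vertices $w$ and $w'$ are fused into one vertex, with the cyclic order
\[
e_0,\ e_0',\ e_1',\ e_1 .
\]
Form $G(B)/(e_0,e_1')$. The edge $e_0'$ is reattached to $v$, and the edge $e_1$ is reattached to $v'$. The result consists of the vertices $v$ and $v'$ joined by one edge of each color. So Lemma~\ref{split} applies. It splits $B$ into a cell with ports $e_0,e_1'$ and a cell with ports $e_0',e_1$.

The ports $e_0,e_1$ are the two sides of one switch, and so are $e_0',e_1'$. Hence the two new cells form a single cycle. By the proof of Proposition~\ref{link}, this cycle is a flip torus. The arc $a$ in Lemma~\ref{split} runs once over the $1$-handle, so the new core is a band sum along the handle.
\end{proof}

The rest of this subsection is needed only for $n>1$. Fix a longitude $\lambda$ and a meridian $\mu$ of a flip torus $V$. If the dividing curves have class $q\lambda+p\mu$, we call $s(V)=p/q$ the {\em slope\/} of $V$. With this convention, the standard neighborhood of a Legendrian knot with contact framing $\lambda+f\mu$ has slope $f$.

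\begin{lem}\label{slope}
There is a constant $c<1$ with the following property. Suppose that $V'$ lies in a ball that is disjoint from $V$ and whose boundary meets $\gamma$ once. Then
\[
s(V\#V')=s(V)+s(V')+c .
\]
Here $V'$ has the Seifert longitude, and $V\#V'$ has the connected sum of the two longitudes.
\end{lem}

\begin{proof}
The core of $V\#V'$ is the connected sum of the cores. The two positive strips on the boundary of a flip torus define a normal line field along its core, and the slope is the twisting of this line field.

The following data in the proof of Lemma~\ref{merge} are the same for all $V,V',\gamma$, up to an orientation-preserving diffeomorphism: the ball $B$, its ports, its dividing sets, the cocore of the handle, and the cutting disk. So the new line field differs from the connected sum of the old ones by a fixed number $c$ of twists.

To estimate $c$, let $V$ and $V'$ be two separated copies, in the standard $S^3$, of the exterior of a Legendrian unknot with $tb=-2$. These are unknotted flip tori of slope $-1/2$. Then $V\#V'$ is unknotted and has slope $c-1$. If this slope were nonnegative, $V\#V'$ would contain a Legendrian unknot with $tb\geq0$, contrary to the Bennequin inequality.
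\end{proof}

\begin{emf}\label{trefoil}
{\em A knotted flip that changes nothing.\/}
We use the following result of Etnyre and Honda~\cite[Section~5]{EH}, in the form given by Etnyre, LaFountain and Tosun~\cite[Construction~3.2]{ELT}. For every $k\geq2$ the exterior of the right-handed trefoil has a contact structure with convex boundary and two dividing curves of slope $1/k$, such that filling it with either of the two universally tight solid tori gives the standard tight $S^3$.

For $k=2$ this gives a flip torus $T\subset S^3$ of slope $1/2$ whose core is a right-handed trefoil and whose flip is tight. Remove a small standard ball from $S^3\setminus T$ and embed the rest in a Darboux chart. Thus every open set of a contact manifold contains a copy of $T$. By F3, the flip along this copy is isotopic to the original structure by an isotopy supported in a ball.
\end{emf}

\begin{lem}\label{transfer}
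Let $\xi$ and $\eta$ be contact structures on $M$, and let $V_1,\dots,V_k$ be disjoint flip tori for $\xi$ in an open set $O$. Then there are disjoint flip tori $V_1^*,\dots,V_k^*\subset O$ for $\xi$ such that:
\begin{description}
\item[1] $\xi^{V_j^*}$ is isotopic to $\xi^{V_j}$ for every $j$;
\item[2] $\eta$ is isotopic to a structure that agrees with $\xi$ near $V_1^*\cup\dots\cup V_k^*$.
\end{description}
All the isotopies have compact support in $O$.
\end{lem}

\begin{proof}
Let $V_j^*$ be the sum of $V_j$ with $m$ small copies of $T$, formed as in Lemma~\ref{slope}. Statement~1 follows from Lemma~\ref{merge} and~\ref{trefoil}. By Lemma~\ref{slope},
\[
s(V_j^*)=s(V_j)+m\bigl(\tfrac12+c\bigr)<s(V_j)+\tfrac32m .
\]

Choose an $\eta$-Legendrian link isotopic in $O$ to the link of cores of the $V_j$. Let $f_j$ be its contact framings. A connected sum with the right-handed trefoil with $tb=1$ raises the contact framing by $2$. So the link of cores of the $V_j^*$ has an $\eta$-Legendrian representative with framings $f_j+2m$. Take $m$ so large that $s(V_j^*)<f_j+2m$ for all $j$.

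The standard neighborhood of a Legendrian knot with framing $f$ contains concentric solid tori with convex boundary of every rational slope less than $f$ and with any positive even number of dividing curves~\cite{Honda}. So we find flip tori for $\eta$ with the same slopes and numbers of dividing curves as the $V_j^*$. We can also match the Euler numbers on oriented meridian disks. Indeed, the standard neighborhood has a coorientation-preserving contact involution that reverses its core, and this involution preserves slopes and changes the sign of that Euler number.

An isotopy in $O$ now carries these solid tori to the $V_j^*$ and matches their dividing sets and positive regions. Statement~2 follows from F2 and Lemma~\ref{two}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
If no set $A$ is given, we put $A=\emptyset$.

\begin{emf}
{\em The case $n=1$.\/}
We begin with the usual construction of a contact cell decomposition~\cite{GirouxICM, EtnyreLectures}, carried out for two structures at once as in~\cite{CGH}. Take a triangulation of $M$ so fine that the union of the simplices meeting any given simplex lies in an open set on which both structures are tight. We also require that the simplices close to $A$ lie in the open set where $\xi_0=\xi_1$, and that some simplices are far from $A$. Near $A$ we shall move only the triangulation and not the structures.

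By the Darboux theorem, we make the structures equal on small standard balls around the vertices. Approximate each edge by a $\xi_0$-Legendrian arc and by a $\xi_1$-Legendrian arc that coincide near their ends. After stabilizations, the two arcs have the same contact framing, which is negative with respect to the adjacent faces. By the Legendrian neighborhood theorem, a $C^0$-small isotopy of $\xi_1$ makes the arcs coincide and makes the structures equal near them.

Let $U$ be the union of the balls and of thin standard neighborhoods of the arcs. Then $W=M\setminus\Int U$ is a difference region. As in the cited construction, the faces meet $W$ in disjoint disks with Legendrian boundaries. For each structure these disks can be made convex, and they cut $W$ into truncated simplices that are tight. Their dividing sets have no closed components, by F3.

Apply Lemma~\ref{open} to each of these disks. On the faces of the simplices close to $A$ the structures already agree, and we use no switches. These simplices then become components of $W$ on which $\xi_0=\xi_1$, and we discard them. On at least one other face we use a nonempty family of switches.

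We now have a difference region disjoint from $A$ with a nonempty switch system. By Proposition~\ref{link}, $\xi_1$ is obtained from $\xi_0$, up to isotopy, by simultaneous flips along finitely many disjoint flip tori in $M\setminus A$. The complement of these solid tori in $M\setminus A$ is connected. So Lemma~\ref{merge} reduces their number, one at a time, to one.
\end{emf}

\begin{emf}
{\em The general case.\/}
We use induction on $n$. Suppose that $V_1,\dots,V_{n-1}$ have been constructed. Apply Lemma~\ref{transfer} with $\xi=\xi_0$, $\eta=\xi_n$ and $O=M\setminus A$. After replacing each $V_j$ by $V_j^*$ and isotoping $\xi_n$, we may assume that $\xi_n=\xi_0$ near
\[
A'=A\cup V_1\cup\dots\cup V_{n-1}.
\]
The complement of $A'$ is nonempty and connected. The case $n=1$, applied to $\xi_0$, $\xi_n$ and $A'$, gives $V_n$. \qed
\end{emf}

\section{Legendrian surgery and transverse knots}

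\subsection{Even flips and Legendrian surgery}

\begin{lem}\label{even}
Let $V$ be an even flip torus in $(M,\xi)$. There is a Legendrian knot $L$ in a closed contact manifold $(Y,\eta)$ whose exterior is $(M\setminus\Int V,\xi)$, such that the Legendrian surgeries on $S_+L$ and $S_-L$ are $(M,\xi)$ and $(M,\xi^V)$.
\end{lem}

\begin{proof}
Let $\mu$ and $\delta$ be the classes in $H_1(\p V)$ of a meridian and of a dividing curve. They are primitive and have intersection number $\pm2$. So $(\delta+\mu)/2$ and $(\delta-\mu)/2$ are integral classes, which meet $\delta$ once with opposite signs.

Fill $M\setminus\Int V$ with the standard neighborhood of a Legendrian knot $L$ whose meridian is one of these two classes. Its contact framing is $\delta$. Then $\mu$ has contact surgery coefficient $-2$ for one choice and $+2$ for the other. Take the first. The two tight structures on $V$ are the two contact $(-2)$-surgeries on $L$. By~\cite{DG, DGS} these are the Legendrian surgeries on $S_+L$ and $S_-L$. Orient $L$ so that the first gives $\xi$.
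\end{proof}

Whether a flip is even is decided by a homotopy invariant. Every cooriented plane field $\xi$ on $M$ is the field of complex tangencies on the boundary of a compact almost complex $4$-manifold $Z$, see Gompf~\cite[Section~4]{Gompf}. Put
\[
p(\xi)=\chi(Z)+\sigma(Z)\in\Z/4 .
\]
For a closed almost complex $4$-manifold, $\chi+\sigma$ is divisible by $4$. Gluing $Z$ to a fixed filling of $(-M,\xi)$ shows that $p(\xi)$ depends only on the homotopy class of $\xi$.

Every closed contact $3$-manifold is given by a contact $(\pm1)$-surgery diagram in $S^3$, see~\cite{DG}. If $X$ is the handlebody of the diagram and $q$ coefficients equal $+1$, then one can take $Z=X\#q\,\mathbb CP^2$, see~\cite[Section~3]{DGS}. Hence
\begin{equation}\label{parityformula}
p(\xi)=\chi(X)+\sigma(X)+2q .
\end{equation}

\begin{prop}\label{parity}
An even flip preserves $p$, and an odd flip changes $p$ by $2$.
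\end{prop}

\begin{proof}
By Lemma~\ref{even}, the two sides of an even flip have surgery diagrams that differ in one zigzag. They have the same $X$ and $q$.

For an odd flip, use the $S^1$-invariant models on $D^2\times S^1$. They are given by maps $D^2\to S^2$. So two invariant plane fields that agree near the boundary and have the same Euler number on $D^2$ are homotopic relative to the boundary. Start with the tight structure of Euler number $+1$, and perform an invariant simple Lutz twist along a fiber over $R_+$. This creates a negative disk inside $R_+$ and lowers the Euler number to $-1$. Thus the flip is homotopic to a simple Lutz twist.

By~\cite{DGSLutz}, a simple Lutz twist is the result of two contact $(+1)$-surgeries. After a handle slide, the second knot is a $0$-framed meridian of the first. So $\chi(X)$ and $q$ increase by $2$, and $\sigma(X)$ is unchanged. By~\eqref{parityformula}, $p$ changes by $6\equiv2$.
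\end{proof}

\begin{thm}\label{surgery}
Let $\xi_0$ and $\xi_1$ be contact structures on $M$ with $p(\xi_0)=p(\xi_1)$, for example two homotopic structures. Then:
\begin{description}
\item[1] there is a Legendrian knot $L$ in a closed contact manifold $(Y,\eta)$ such that $(M,\xi_0)$ and $(M,\xi_1)$ are the Legendrian surgeries on $S_+L$ and $S_-L$;
\item[2] $(M,\xi_0)$ and $(M,\xi_1)$ are supported by open books $(\Sigma,h\circ\tau_a)$ and $(\Sigma,h\circ\tau_b)$ with the same $\Sigma$ and $h$, where $\tau_a$ and $\tau_b$ are right-handed Dehn twists.
\end{description}
Conversely, statement~1 implies that $p(\xi_0)=p(\xi_1)$.
\end{thm}

\begin{proof}
The flip given by Theorem~\ref{main} is even by Proposition~\ref{parity}. So Lemma~\ref{even} gives statement~1.

Include $L$ in the $1$-skeleton of a contact cell decomposition of $Y$. This puts $L$ on a page of a supporting open book. After two positive stabilizations, the page of the new open book $(\Sigma,h)$ contains curves $a$ and $b$ that realize $S_+L$ and $S_-L$. Legendrian surgery on such a curve composes the monodromy with the right-handed Dehn twist about it. See~\cite{EtnyrePlanar, EtnyreLectures} for these facts. This gives statement~2.

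The converse follows from~\eqref{parityformula}.
\end{proof}

For example, any two of the tight structures $\ker(\cos kz\,dx-\sin kz\,dy)$, $k\geq1$, on the $3$-torus are the Legendrian surgeries on the two stabilizations of one knot, however far apart their Giroux torsions are.

\subsection{Transverse knots of one knot type}

\begin{thm}\label{knots}
Let $K_0,K_1,\dots,K_n$ be transverse links in $(M,\xi)$ that are isotopic as oriented links. There are disjoint even flip tori $V_1,\dots,V_n\subset M\setminus K_0$ and contactomorphisms
\[
\varphi_j:(M,\xi^{V_j})\to(M,\xi),\qquad \varphi_j(K_0)=K_j,
\]
that are smoothly isotopic to the identity. The same holds for Legendrian links that are isotopic as framed oriented links.
\end{thm}

\begin{proof}
Let $\psi_j$ be the end of an ambient isotopy that takes $K_0$ to $K_j$. By the neighborhood theorem for transverse, respectively Legendrian, links we may assume that $\psi_j$ preserves $\xi$ near $K_0$. Apply Theorem~\ref{main} to $\xi_0=\xi$, $\xi_j=\psi_j^*\xi$ and $A=K_0$. Compose the resulting diffeomorphisms with the $\psi_j$. The flips are even by Proposition~\ref{parity}, since $\xi_j$ is homotopic to $\xi$.
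\end{proof}

\begin{cor}
Two transverse links of the same oriented link type in $(M,\xi)$ can be presented by contact surgery diagrams that are identical except for the sign of one zigzag on one surgery curve with coefficient $-1$.
\end{cor}

\begin{proof}
Apply Lemma~\ref{even} to $V_1$. The link $K_0$ lies in the exterior of $L$ in $Y$. Present $Y$ by a contact surgery diagram. By general position, $K_0\cup L$ can be drawn in the complement of the surgery curves. Add $S_+L$ or $S_-L$ to the diagram with coefficient $-1$.
\end{proof}

Finally we describe how the framing is recorded by the flip. For a transverse knot $K$ with a Seifert surface $\Sigma$, let $\beta(K,\Sigma)$ be its Bennequin invariant.

\begin{prop}\label{bennequin}
In Theorem~\ref{knots}, let $K_0$ be a transverse knot with a Seifert surface $\Sigma$, and let $\ell$ be the core of $V_1$. Then $2[\ell]=0$ in $H_1(M)$, and for a suitable orientation of $\ell$
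\[
\beta(K_1,\varphi_1(\Sigma))-\beta(K_0,\Sigma)=2\lk(\ell,K_0).
\]
If the two Bennequin invariants are equal, then $K_0$ and $K_1$ bound smoothly isotopic Seifert surfaces that have contactomorphic neighborhoods, and in particular the same characteristic foliation.
\end{prop}

\begin{proof}
The flip changes the Euler number on a meridian disk of $V_1$ by $\pm2$, and it changes nothing outside $V_1$. So the Euler classes of $\xi$ and $\xi^{V_1}$, absolute or relative to $K_0$, differ by twice the class dual to $\pm\ell$. The two structures are homotopic, so $2[\ell]=0$. Hence $\lk(\ell,K_0)=\ell\cdot\Sigma$ does not depend on $\Sigma$. The Bennequin invariant is minus the relative Euler number on $\Sigma$, and the formula follows.

If $\ell\cdot\Sigma=0$, isotope $\Sigma$ so that it meets $V_1$ in meridian disks, and remove these disks in pairs by adding tubes along $\p V_1$. The new Seifert surface $\Sigma'$ is disjoint from $V_1$. So $\varphi_1$ preserves $\xi$ near $\Sigma'$, and $\Sigma'$ and $\varphi_1(\Sigma')$ are the required surfaces.
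\end{proof}

\begin{rem}
The tight structure on $S^3$ is unique~\cite{EliashbergTight}. So in the standard $S^3$, the transverse knots of the knot type of $K$ are exactly those obtained from $K$ by one flip in its complement that leaves $S^3$ tight. Those with the same Bennequin invariant come from the flip tori whose cores have linking number zero with $K$.

Our results do not say which flips preserve tightness, or which flips change a given transverse knot. They also give no bound on the complexity of the knot type of the flip torus.
\end{rem}

\end{document}
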